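\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\GG}{\Gamma\backslash G}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[Hybrid sub-Weyl bounds]{Sub-Weyl bounds for twists of $GL(2)$
$L$-functions in the level, conductor and $t$ aspects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic newform of weight $k\geq 2$ and level $N$, let $\chi$ be a
primitive character modulo $q$ with $(q,N)=1$, and put $Q=q|t|\sqrt N$. If
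$Q^{\eta}\leq (q|t|/N)^{1/3}\leq |t|Q^{-\eta}$ for some $\eta>0$, we prove that
$$
L\left(\frac12+it,f\otimes\chi\right)\ll_{k,\eta}Q^{1/3-\delta\eta}
$$
with an absolute $\delta>0$. For fixed $f$ this breaks the Weyl barrier for all
$q\leq|t|^{2-\eta}$, and for all characters to sufficiently smooth squarefree moduli
once $|t|$ exceeds an arbitrarily small power of $q$.
\end{abstract}

\keywords{Sub-Weyl bounds, $GL(2)$ $L$-functions, twists, Vinogradov's method}
\subjclass[2020]{11F66, 11M41, 11L07}
\maketitle
\tableofcontents

\section{Introduction}

Let $f(z)=\sum_{n\geq1}\lambda(n)n^{(k-1)/2}e(nz)$ be a holomorphic newform of
weight $k\geq2$, level $N$ and arbitrary nebentypus, with $\lambda(1)=1$. If $\chi$ is
primitive modulo $q$ and $(q,N)=1$, then $f\otimes\chi$ is a newform of level $Nq^2$,
whose $L$-function is
\[
L(s,f\otimes\chi)=\sum_{n=1}^{\infty}\lambda(n)\chi(n)n^{-s}.
\]
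For $|t|\geq1$ write $Q=q|t|\sqrt N$, so that the analytic conductor at $1/2+it$ has
size $Q^2$. The convexity bound is $Q^{1/2+\varepsilon}$, and $Q^{1/3+\varepsilon}$ is
called the Weyl bound. The latter has been reached only in special families, and
the problem considered here is to pass it when several parameters grow together.

For $N=q=1$, Good \cite{Good} proved that
\[
L\left(\frac12+it,f\right)\ll_{f,\varepsilon}|t|^{1/3+\varepsilon}.
\]
See \cite{Jut} for another proof and \cite{Agg}, \cite{BMN} for arbitrary fixed level.
For fixed $f$ and general $\chi$ one has bounds of Burgess type, with exponent $3/8$
(see \cite{Byk}, \cite{BH}, \cite{Yang}). The Weyl exponent is known for certain
self-dual central values by the work of Conrey and Iwaniec \cite{CI} and of Petrow and
Young \cite{PY}. For $q$ a power of a fixed prime it was obtained in \cite{BM} and
\cite{MS}, and jointly in $q$ and $t$ by Gao, Luo and Qi \cite{GLQ}. Khan \cite{Khan}
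obtained it at the central point when the level is a prime of about the size of $q$.
Following the work \cite{HMQ} on exponential sums, Holowinsky, Munshi, Sharma and
Streipel \cite{HMSS} went below the Weyl exponent for $N=q=1$, proving
\begin{equation}\label{hmss}
L\left(\frac12+it,f\right)\ll_{f,\varepsilon}|t|^{1/3-1/174+\varepsilon}.
\end{equation}

We prove a sub-Weyl bound in the full conductor, in a range where $|t|$ may be an
arbitrarily small power of $Q$.

\begin{theorem}\label{T1}
Let $f$ be a holomorphic newform of weight $k\geq2$ and level $N$, and let $\chi$ be a
primitive character modulo $q$ with $(q,N)=1$. Let $|t|\geq1$, $Q=q|t|\sqrt N$ and
$\eta>0$. Suppose that
\[
Q^{\eta}\leq\left(\frac{q|t|}{N}\right)^{1/3}\leq|t|Q^{-\eta}.
\]
Then, with $\delta=10^{-16}$,
\[
L\left(\frac12+it,f\otimes\chi\right)\ll_{k,\eta}Q^{1/3-\delta\eta}.
\]
\end{theorem}

For a fixed form, part of the character can be moved into the level. This gives the
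following companion to \eqref{hmss}.

\begin{theorem}\label{T2}
Let $f$, $\chi$, $t$ and $\delta$ be as above, with no assumption on $q|t|/N$, and let
$0<\eta<1$. Suppose that one of the following holds:
\begin{enumerate}
\item $q\leq|t|^{2-\eta}$;
\item $|t|\geq q^{\eta}$, and every prime power dividing $q$ is at most $|t|^{1-\eta}$.
\end{enumerate}
Then
\[
L\left(\frac12+it,f\otimes\chi\right)\ll_{f,\eta}(q|t|)^{1/3-\delta\eta^2/10}.
\]
\end{theorem}

\begin{remark}
Theorem \ref{T1} requires no factorization of $N$ or $q$, and no self-duality. With
$q=1$ it gives a sub-Weyl bound for all newforms of level $N\leq|t|^{1-\eta}$. The
constant $\delta$ has not been optimized, and for $N=q=1$ the bound \eqref{hmss} is much
stronger. The saving over the Weyl bound comes entirely from the archimedean place,
so we obtain nothing for bounded $t$. Maass forms are not treated.
\end{remark}

To deduce Theorem \ref{T2}, put $\eta'=\eta^2/10$ and assume that $Q\asymp_f q|t|$ is
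large. In case (1) we have $|t|(q|t|)^{-1/3}\geq(q|t|)^{\eta/9}$, and Theorem \ref{T1}
applies with $\eta'$. In case (2), let $r\mid q$ with $(r,q/r)=1$, and factor
$\chi=\chi_1\chi_2$ with moduli $r$ and $q/r$. The form $f\otimes\chi_1$ has level
$Nr^2$. For this form and $\chi_2$ the value of $Q$ is unchanged, and the hypothesis of
Theorem \ref{T1} reads
\[
Q^{\eta'}\leq r^{-1}(q|t|/N)^{1/3}\leq|t|Q^{-\eta'}.
\]
Since $|t|\geq(q|t|)^{\eta/2}$, the left inequality holds for $r=1$, the right one
holds for $r=q$, and $|t|^{\eta}\geq Q^{2\eta'}$. Multiply together the prime powers
exactly dividing $q$, one at a time, and stop when the right inequality first holds.
The left one then holds too, and Theorem \ref{T2} follows.

We turn to Theorem \ref{T1}. By complex conjugation it suffices to bound
$L(1/2-it,f\otimes\chi)$ for $t\geq1$, and we may assume that $Q$ is large. Put
\[
R=\left(\frac{qt}{N}\right)^{1/3},\qquad P=Q^{\eta/100},\qquad
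\Lambda=\frac{R\sqrt P}{K},\qquad \ell=\frac{\Lambda}{t\log Q},
\]
where $1\leq K\leq P^{1/100}$ is a parameter. Then $NR^2=Q^{2/3}$ and
\begin{equation}\label{range}
P^{100}\leq\Lambda\leq tP^{-99}.
\end{equation}
Define
\[
I(\tau)=\frac1{\ell\sqrt\pi}\int_0^{i\infty}(f\otimes\chi)(z)
\exp\left(-\frac{(\log z-\tau)^2}{\ell^2}\right)z^{k/2-it}\frac{\mathrm{d}z}{z}
\]
and
\[
\cS(X)=t^{(1-k)/2}\int_{\log X}^{\log 2X}I(\tau)\dd\tau .
\]
By Lemma \ref{Lafe} below,
\begin{equation}\label{afe}
L\left(\frac12-it,f\otimes\chi\right)\ll
Q^{\varepsilon}\left(\frac{Q^{1/3}}{K}+\sup_X|\cS(X)|\right),
\qquad \frac{1}{q\sqrt N}\leq X\leq\frac{RK^2}{q}.
\end{equation}
From now on $X$ is fixed in this range.

The integral $I(\tau)$ is concentrated on $q$ arcs, and we will group those arcs
which nearly coincide modulo $\Gamma=\Gamma_0(N)$. Let $G=SL(2,\mathbb R)$ and
$n(\xi)=\left(\begin{smallmatrix}1&\xi\\0&1\end{smallmatrix}\right)$. Denote by
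$[\xi,\upsilon,\beta]$ the element of $G$ with positive lower right entry which acts by
\[
w\longmapsto\xi+\frac{\upsilon w}{1-\beta w}.
\]
We use the Haar measure given in these coordinates by
$\mathrm{d}g=\upsilon^{-2}\dd\xi\dd\upsilon\dd\beta$. Let $\Omega$ be the set of elements
\begin{equation}\label{chart}
g_{\tau,x,y}=\left[e^{\tau},\frac{e^{\tau}(1+\alpha)}{t},\beta\right],\qquad
\alpha=\frac{2\pi Py}{\Lambda},\quad \beta=\frac{2\pi Px}{\Lambda^2},
\end{equation}
with $X\leq e^\tau\leq2X$ and $0\leq x,y\leq1$. On $\Omega$ we have
\begin{equation}\label{haar}
\mathrm{d}g=\frac{4\pi^2\mu}{q(1+\alpha)^2}\dd\tau\dd x\dd y,\qquad\text{where}\quad
\mu=\frac{qtP^2}{\Lambda^3}=NK^3\sqrt P.
\end{equation}
For $g\in G$ let $\cX_g$ be the finite set of pairs $\nu=(\gamma,b)$ with
$\gamma\in\Gamma$, $0\leq b<q$ and $n(-b/q)\gamma g\in\Omega$. Write
$\tau_\nu,x_\nu,y_\nu$ for the coordinates of this element of $\Omega$. Unfolding gives
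\begin{equation}\label{first}
\int_{\GG}\#\cX_g\dd g\ll\mu .
\end{equation}
Finally, put
\[
\cD(g)=\sup_{|a_\nu|\leq1}\int_{\mathbb R}e^{-\pi u^2}
\Big|\sum_{\nu\in\cX_g}a_\nu e\big(P(y_\nu u+x_\nu u^2)\big)\Big|^2\dd u .
\]
Theorem \ref{T1} is a consequence of \eqref{afe} and two propositions.

\begin{proposition}\label{P1}
For $1\leq K\leq P^{1/100}$ we have
\[
|\cS(X)|^2\ll\frac{Q^{2/3+\varepsilon}}{K^2}
\left(1+\frac1\mu\int_{\GG}\cD(g)\dd g\right).
\]
\end{proposition}

\begin{proposition}\label{P2}
Let $\kappa=6\cdot10^{-13}$. For $1\leq K\leq P^{\kappa/30}$ we have
\[
\int_{\GG}\cD(g)\dd g\ll\mu Q^{\varepsilon}.
\]
\end{proposition}

Indeed, we take $K=P^{\kappa/30}=Q^{2\delta\eta}$.

\begin{remark}
The use of modular transformations to lower the frequency of short arcs is in the
spirit of Jutila \cite{Jut}, and Cauchy's inequality on $\GG$ is applied as in
Venkatesh \cite{Ven}. The determinant equation in Section 4 is the one that occurs in
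the second moment method of \cite{Byk} and \cite{BH}. Estimating the off-diagonal terms
of $\cD(g)$ in absolute value would allow only $K=1$, which is the Weyl bound. We have no
usable description of the points $(x_\nu,y_\nu)$, but we can show that they are well
spaced. The cancellation then comes from Vinogradov's bilinear method
(see \cite[\S8.5]{IK}), carried out for arbitrary well-spaced sets in the plane.
\end{remark}

\noindent{\bf Notation.}
We write $e(z)=e^{2\pi iz}$, and $\|\theta\|$ is the distance from $\theta$ to
$\mathbb Z$. The small positive number $\varepsilon$ may change from line to line.
Implied constants may depend on $k$, $\eta$ and $\varepsilon$. We put
$\Gamma_\infty=\{n(l):l\in\mathbb Z\}$, and $(f|g)(w)=(cw+d)^{-k}f(gw)$ when $g$ has
bottom row $(c,d)$. Recall that $\mathrm{vol}(\GG)\ll N^{1+\varepsilon}$.

\section{Period integrals and mean value estimates}

\noindent{\bf 2.1. Two facts on cusp forms.}

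\begin{lemma}\label{Lafe}
The estimate \eqref{afe} holds.
\end{lemma}

\begin{proof}
Put $F=f\otimes\chi$. For $v\in\mathbb C$ and $s=k/2-it+v$ we have
\[
H(v):=\int_{\mathbb R}I(\tau)e^{v\tau}\dd\tau
=e^{\ell^2v^2/4}(2\pi)^{-s}e^{i\pi s/2}\Gamma(s)L\left(\frac12-it+v,F\right).
\]
By Stirling's formula $|H(0)|\asymp t^{(k-1)/2}|L(1/2-it,F)|$. The Fricke relation
\[
F\left(\frac{-1}{Nq^2z}\right)=\epsilon_F(q\sqrt Nz)^k\,\overline{F(-\bar z)},
\qquad|\epsilon_F|=1,
\]
shows that $I(2\tau_0-\tau)$ is $\overline{I(\tau)}$ times a constant of modulus one,
where $e^{\tau_0}=1/(q\sqrt N)$. Hence
$|H(0)|\leq2|\int_{\tau_0}^\infty I(\tau)\dd\tau|$.

Let $X_1$ be the least number $2^je^{\tau_0}$ exceeding $RK^2/q$, and let
$\sigma=1/2+\varepsilon$. Stirling's formula, Deligne's bound and $\ell^{-1}\leq t$ give
\[
\int_{\log X_1}^{\infty}I(\tau)\dd\tau
=\frac1{2\pi i}\int_{(\sigma)}H(v)X_1^{-v}\frac{\mathrm{d}v}{v}
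\ll t^{(k-1)/2}\left(\frac{t}{X_1}\right)^{\sigma}\log Q .
\]
Here $t/X_1\leq Q^{2/3}K^{-2}$. The range $e^{\tau_0}\leq e^\tau\leq X_1$ consists of
$O(\log Q)$ dyadic intervals, and the lemma follows.
\end{proof}

\begin{lemma}\label{Lms}
For every compactly supported $\Psi\in L^2(\mathbb R)$,
\[
\int_{\GG}\left|\int_{\mathbb R}(f|g)(r+i)\Psi(r)\dd r\right|^2\dd g
\ll N^{1+\varepsilon}\int_{\mathbb R}|\Psi(r)|^2\dd r.
\]
\end{lemma}

\begin{proof}
The number $C_f=\int_{\GG}|(f|g)(i)|^2\dd g$ is an absolute multiple of the unnormalized
Petersson norm $\langle f,f\rangle$. Thus $C_f\ll N^{1+\varepsilon}$ by the standard
Rankin--Selberg estimate. For $w,w'$ in the upper half plane,
\[
\int_{\GG}(f|g)(w)\overline{(f|g)(w')}\dd g
=C_f\left(\frac{w-\overline{w'}}{2i}\right)^{-k}.
\]
Indeed, both sides are holomorphic in $w$ and antiholomorphic in $w'$, and they agree for
$w=w'$ by the right invariance of $\mathrm{d}g$. For $w=r+i$ and $w'=r'+i$ the right side
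is $O(C_f(1+|r-r'|)^{-2})$, so Young's inequality completes the proof.
\end{proof}

\noindent{\bf 2.2. The double large sieve and a mean value theorem.}
The first result is due to Bombieri and Iwaniec \cite[Lemma 2.4]{BI}.

\begin{lemma}\label{Ldls}
Let $\mathbf x$ and $\mathbf y$ run over finite families in $\mathbb R^D$ with
$|x_j|\leq A_j$ and $|y_j|\leq B_j$. If $|a_{\mathbf x}|,|b_{\mathbf y}|\leq1$, then
\[
\Big|\sum_{\mathbf x,\mathbf y}a_{\mathbf x}b_{\mathbf y}e(\mathbf x\cdot\mathbf y)\Big|^2
\ll_D N_1N_2\prod_{j=1}^D(1+A_jB_j).
\]
Here $N_1$ counts the pairs $\mathbf x,\mathbf x'$ with $|x_j-x_j'|\leq1/B_j$ for all $j$,
and $N_2$ counts the pairs $\mathbf y,\mathbf y'$ with $|y_j-y_j'|\leq1/A_j$ for all $j$.
\end{lemma}

We also need a form of Vinogradov's mean value theorem for real points. Call a finite
family $\cY\subset[-1,1]^2$ \emph{$n$-spaced} if each square of side $1/n$ contains
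$O(1)$ of its members. Let $\cJ\subset\mathbb Z_{\geq0}^2\setminus\{0\}$ be a finite set
such that $\cJ\cup\{0\}$ is closed under decreasing either coordinate. We use the
multi-index notation $v^{\bj}$ and $|\bj|=j_1+j_2$, and we put
\[
d=\max_{\bj\in\cJ}|\bj|,\qquad s_0=\lfloor d\,\#\cJ/2\rfloor+1.
\]
Let $\epsilon=(\epsilon_{\bj})_{\bj\in\cJ}$ be positive numbers, nondecreasing in each
coordinate of $\bj$. Denote by $T_s(\cY,\epsilon)$ the number of
$(v_1,\dots,v_{2s})\in\cY^{2s}$ with
\[
\Big|\sum_{l=1}^s\big(v_l^{\bj}-v_{s+l}^{\bj}\big)\Big|\leq\epsilon_{\bj}
\qquad(\bj\in\cJ).
\]
If the $\epsilon_{\bj}$ are multiplied by a constant, or constants are added inside the
absolute values, the number of solutions remains $O(T_s(\cY,\epsilon))$. To see this,
sort the sums of $s$ terms into boxes with sides $\epsilon_{\bj}$ and apply Cauchy's
inequality.

\begin{lemma}\label{Lvin}
Let $n\geq1$, let $\cY$ be $n$-spaced and let $s=(d+1)s_0$. Then
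\[
T_s(\cY,\epsilon)\ll_{\cJ}n^{4s}\prod_{\bj\in\cJ}
\min\Big\{1,\max\big\{\epsilon_{\bj},n^{-|\bj|/2}\big\}\Big\}.
\]
\end{lemma}

\begin{proof}
We follow Vinogradov's iteration. For the moment let $s>s_0$ be arbitrary and let
$n^{-1/d}\leq\sigma\leq1$. Put
$S(\omega)=\sum_{v\in\cY}e(\sum_{\bj}\omega_{\bj}v^{\bj})$. Then $T_s(\cY,\epsilon)$ is
comparable to the integral of $|S|^{2s}$ against the Fej\'er kernel with Fourier
transform $\prod_{\bj}\max\{0,1-|z_{\bj}|/\epsilon_{\bj}\}$. Cut $[-1,1]^2$ into
$O(\sigma^{-2})$ squares $\square$ of side at most $\sigma$, and split
$S=\sum_\square S_\square$ accordingly. By H\"older's inequality,
\[
|S|^{2s}\ll\sigma^{2-4(s-s_0)}\sum_{\square}|S|^{2s_0}|S_\square|^{2(s-s_0)}.
\]
So $T_s(\cY,\epsilon)\ll\sigma^{-4(s-s_0)}T'$ for some $\square$, where $T'$ counts the
solutions in which $s_0$ variables of each sign are free and the others lie in
$\square$.

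Let $v_0$ be a corner of $\square$. Since the $\epsilon_{\bj}$ are nondecreasing, we may
replace each $v_l$ by $v_l-v_0$ at the cost of a constant factor in the inequalities.
The free variables then satisfy
\[
\sum\pm(v_l-v_0)^{\bj}\ll\theta_{\bj}:=
\min\big\{1,\max\{\epsilon_{\bj},\sigma^{|\bj|}\}\big\}\qquad(\bj\in\cJ).
\]
As $\theta_{\bj}\geq1/n$, these conditions persist when each $v_l$ moves by $O(1/n)$. The
number of choices is therefore $O(n^{4s_0})$ times the Lebesgue measure of the real
solutions in a bounded box. The image of a smooth compactly supported density under
$v\mapsto(v^{\bj})_{\bj\in\cJ}$ has Fourier transform $O((1+|\omega|)^{-1/d})$
(see \cite[Chapter VIII, \S3.2]{Stein}). Since $2s_0/d>\#\cJ$, a signed sum of $2s_0$ such
vectors has a bounded density. Thus the free variables can be chosen in
$O(n^{4s_0}\prod\theta_{\bj})$ ways.

Once they are fixed, rescale the other variables by $v\mapsto(v-v_0)/\sigma$. This gives
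a $\sigma n$-spaced family $\cY_1$ such that
\[
\frac{T_s(\cY,\epsilon)}{n^{4s}}\ll
\frac{T_{s-s_0}\big(\cY_1,(\epsilon_{\bj}\sigma^{-|\bj|})\big)}{(\sigma n)^{4(s-s_0)}}
\prod_{\bj\in\cJ}\theta_{\bj}.
\]
The new tolerances are again nondecreasing. Apply this inequality $d$ times with the
same $\sigma=n^{-1/(2d)}$. This is permitted because the spacing parameter never falls below
$n^{1/2}$. Estimate the last count trivially. The factors belonging to $\bj$ multiply to
$\min\{1,\max\{\epsilon_{\bj},\sigma^{d|\bj|}\}\}$, as required.
\end{proof}

\section{Estimating $\cS(X)$}

In the definition of $I(\tau)$ insert
\[
(f\otimes\chi)(z)=\frac{1}{\mathfrak g}\sum_{0\leq b<q}\overline{\chi}(b)
f\left(z+\frac bq\right),
\]
where $\mathfrak g$ is the Gauss sum of $\overline\chi$. Fix $x,y\in[0,1]$ and put
\[
g=g_{\tau,x,y},\qquad \psi(w)=\frac{(1+\alpha)w}{1-\beta w},
\qquad\text{so that}\quad gw=e^{\tau}\left(1+\frac{\psi(w)}{t}\right).
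\]
Deform the contour into the segment from $0$ to $g(-\Lambda+i)$, the arc
$g([-\Lambda,\Lambda]+i)$, and the radial half line from $g(\Lambda+i)$ to infinity. On
the first and last parts we have $\arg z\asymp1/t$ and
$|\log|z|-\tau|\geq\frac12\ell\log Q$. Since $f(z)\ll(\mathrm{Im}\,z)^{-k/2-1}$, the
Gaussian makes their contribution smaller than any power of $Q$. Substituting $z=gw$ on
the arc, we obtain
\begin{equation}\label{arc}
\begin{split}
\cS(X)={}&\frac{1}{\mathfrak g\,\ell\sqrt{\pi t}}\sum_{0\leq b<q}\overline\chi(b)
\int_{\log X}^{\log2X}e^{-it\tau}\\
&\times\int_{-\Lambda}^{\Lambda}\big(f|n(b/q)g_{\tau,x,y}\big)(r+i)\,W_{x,y}(r+i)
\dd r\dd\tau+O(1),
\end{split}
\end{equation}
where
\[
W_{x,y}(w)=\psi'(w)^{1-k/2}\left(1+\frac{\psi(w)}t\right)^{k/2-1-it}
\exp\left(-\frac1{\ell^2}\log^2\left(1+\frac{\psi(w)}t\right)\right).
\]

Note that $W_{0,0}(r+i)\ll1$ for $|r|\leq\Lambda$. In the disc $|w|\leq3\Lambda$,
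\[
\psi(w)-w=\alpha w+\beta w^2+O(P^2/\Lambda)\ll P,\qquad\psi'(w)=1+O(P/\Lambda),
\]
and hence
\[
\log\frac{W_{x,y}(w)}{W_{0,0}(w)}=-i(\alpha w+\beta w^2)
+O\left(\frac{P^2\log^2Q}{\Lambda}+\frac{P\Lambda}{t}\right).
\]
By \eqref{range} and Cauchy's estimate for the derivative,
\[
W_{x,y}(\Lambda u+i)=W_{0,0}(\Lambda u+i)\,e\big(-P(yu+xu^2)\big)\big(1+E_{x,y}(u)\big),
\]
with $E_{x,y}(u),E'_{x,y}(u)\ll P^{-90}$ for $|u|\leq2$.

Average \eqref{arc} over $x,y\in[0,1]$, use \eqref{haar}, and fold the resulting
integral over $G$ onto $\GG$. For $\gamma\in\Gamma$ the functions $f|\gamma g$ and $f|g$
differ by a root of unity. Therefore
\[
\cS(X)\ll1+\frac{\sqrt q}{\ell\mu\sqrt t}\int_{\GG}
\left|\int_{-\Lambda}^{\Lambda}(f|g)(r+i)W_{0,0}(r+i)Z_g\left(\frac r\Lambda\right)
\dd r\right|\dd g,
\]
where
\[
Z_g(u)=\phi(u)\sum_{\nu\in\cX_g}a_\nu e\big(-P(y_\nu u+x_\nu u^2)\big)
\big(1+E_{x_\nu,y_\nu}(u)\big).
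\]
Here $a_\nu\ll1$, and $\phi$ is a fixed smooth function supported in $[-2,2]$ and equal
to $1$ on $[-1,1]$. By Fourier inversion the inner integral is
$\int\widehat{Z_g}(\omega)\varphi_\omega(g)\dd\omega$, where
\[
\varphi_\omega(g)=\int_{-\Lambda}^{\Lambda}(f|g)(r+i)W_{0,0}(r+i)
e\left(\frac{\omega r}{\Lambda}\right)\dd r .
\]
Lemma \ref{Lms} gives $\int_{\GG}|\varphi_\omega|^2\dd g\ll\Lambda N^{1+\varepsilon}$ for
every $\omega$. Apply Cauchy's inequality in $(g,\omega)$ with the weight
$1+\omega^2/P^2$. We find that
\[
|\cS(X)|^2\ll1+Q^{\varepsilon}\,\frac{qt}{\Lambda^2\mu^2}\cdot P\Lambda N
\int_{\GG}\int_{\mathbb R}\big(|Z_g(u)|^2+P^{-2}|Z_g'(u)|^2\big)\dd u\dd g .
\]
The integral over $u$ is $O(\cD(g)+P^{-90}(\#\cX_g)^2)$. Taking all $a_\nu=1$ and
$|u|\leq1/(100P)$ in the definition of $\cD(g)$ shows that $(\#\cX_g)^2\ll P\cD(g)$.
Finally,
\[
\frac{qtPN}{\Lambda\mu}=\frac{N\Lambda^2}{P}=\frac{Q^{2/3}}{K^2}.
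\]
This proves Proposition \ref{P1}.

\section{The spacing of the points $(x_\nu,y_\nu)$}

Call $(\gamma,b),(\gamma',b')\in\cX_g$ \emph{parallel} if
$\Gamma_\infty\gamma=\Gamma_\infty\gamma'$, and call the equivalence classes
\emph{rows}. Elements of $\Omega$ have positive lower right entry, so two elements of
$\cX_g$ are parallel exactly when $\gamma'\gamma^{-1}$ is upper triangular. Put
\begin{equation}\label{mdef}
m=\frac{qXP}{\Lambda}\leq K^3\sqrt P .
\end{equation}
The members of a row correspond to elements $[\xi-l/q,\upsilon,\beta]\in\Omega$ with
$\xi,\upsilon,\beta$ fixed and distinct integers $l$, one of which we take to be $0$. They
share the same $x$. Since $1+\alpha_l=t\upsilon/(\xi-l/q)$, we have
$\alpha_l-\alpha_0=l(1+\alpha_l)(1+\alpha_0)/(qt\upsilon)$. Thus
\begin{equation}\label{row}
y_l-y_0=l\zeta\left(1+O\left(\frac P\Lambda\right)\right),\qquad
\zeta=\frac{\Lambda}{2\pi Pqt\upsilon}\asymp\frac1m,\qquad l\ll m .
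\end{equation}

Now let $M\in G$ have bottom row $(c,d)$, and suppose that $[p,\upsilon,\beta]$ and
$M[p,\upsilon,\beta]=[p',\upsilon',\beta']$ both lie in $\Omega$. With $J=cp+d>0$ we have
\[
p'=Mp,\qquad \upsilon'=\frac{\upsilon}{J^2},\qquad\beta'=\beta-\frac{c\upsilon}{J}.
\]
In the coordinates \eqref{chart} this gives
\begin{equation}\label{move}
\varpi:=\frac{J^2p'}{p}=\frac{1+\alpha}{1+\alpha'},\qquad
x-x'=\frac{c\upsilon\Lambda^2}{2\pi PJ}.
\end{equation}
Since $p,p'\asymp X$ and $\upsilon\asymp X/t$, it follows that
\begin{equation}\label{csize}
J\asymp1,\qquad|c|\asymp|x-x'|\frac{Pt}{X\Lambda^2}=|x-x'|\frac{\mu}{m}.
\end{equation}

\begin{lemma}\label{Lpair}
Let $1/P\leq\rho\leq2$, and let $B_g(\rho)$ be the number of non-parallel pairs
$\nu,\nu'\in\cX_g$ with $|x_\nu-x_{\nu'}|\leq\rho$ and $|y_\nu-y_{\nu'}|\leq\rho$. Then
\[
\int_{\GG}B_g(\rho)\dd g\ll\mu Q^{\varepsilon}K^3\sqrt P\rho^2 .
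\]
\end{lemma}

\begin{proof}
After unfolding, the integral is a sum over $0\leq b,b'<q$ and $\gamma\in\Gamma$ with
lower left entry $c\neq0$. Each term is the volume of the set of $g\in\Omega$ for which
$Mg\in\Omega$ and the coordinates $x,y$ of $g$ and $Mg$ differ by at most $\rho$, where
\[
M=n(-b'/q)\,\gamma\,n(b/q)=\begin{pmatrix}A/q&B/q^2\\c&D/q\end{pmatrix}.
\]
Here $A,B,D$ are integers, $N\mid c$, $(c,q)$ divides $A$ and $D$, and
\[
AD-Bc=q^2 .
\]
We have $D\equiv bc\bmod q$, and $M$ and $b$ determine $b'$ and $\gamma$. So each $M$
occurs at most $(c,q)$ times.

Put $\vartheta=\rho P/\Lambda$. By \eqref{move} we have $\varpi-1\ll\vartheta$. Direct
computation, using $A/q=1/J+cp'$ and $p=e^\tau$, gives
\begin{equation}\label{ident}
\frac{B}{q^2}=\frac{p(\varpi-1)}{J}-cpp',\qquad
\frac{\mathrm{d}\log\varpi}{\mathrm{d}\tau}=\frac{2cp}{J}+\frac1\varpi-1 .
\end{equation}
For fixed $M$, the quantities $p'$, $J$ and $\varpi$ are rational functions of $p$ of
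bounded degree. The conditions $p,p'\in[X,2X]$, $J>0$ and $\varpi-1\ll\vartheta$
therefore define $O(1)$ intervals of $\tau$. By the second identity and \eqref{haar}, the
volume attached to $M$ is
\[
\ll\frac{\mu}{q}\min\left\{1,\frac{\vartheta}{|c|X}\right\}.
\]
The first identity gives $B\ll q^2X(\vartheta+|c|X)$, and \eqref{csize} gives
$c\ll\rho\mu/m$. Since $(q,N)=1$, we also have
\[
\sum_{0<|c|\leq C,\ N\mid c}(c,q)\ll Q^{\varepsilon}C/N .
\]

Suppose first that $ABD\neq0$. Given $B$ and $c$, there are $O(Q^\varepsilon)$ pairs
$(A,D)$ by the divisor bound. These terms contribute
\[
\ll Q^\varepsilon\frac\mu q\cdot q^2X\vartheta\cdot\frac{\rho\mu}{mN}
=Q^\varepsilon\frac{\mu^2\rho^2}{N}=\mu Q^\varepsilon K^3\sqrt P\rho^2 .
\]
If $B=0$, then $AD=q^2$, and $|c|X\ll\vartheta$ by \eqref{ident}. The contribution is
$O(\mu Q^\varepsilon\vartheta/(qXN))$, and $qXN\geq1$. If $AD=0$, then $c\mid q^2$, and
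either $J=cp$ or $1/J=-cp'$. Hence $|c|X\asymp1$ and $A,D\ll q$. For each $c$ there are
$O(q/(c,q))$ such matrices, and they contribute $O(\mu Q^\varepsilon\vartheta)$ in total.
Since $\vartheta\ll P^{-99}$, the last two cases are acceptable.
\end{proof}

\section{Estimating $\cD(g)$--I}

\noindent{\bf 5.1. The kernel and the close pairs.}
Opening the square in $\cD(g)$ gives
\[
\sum_{\nu,\nu'}a_\nu\overline{a_{\nu'}}\,\Phi(x_\nu-x_{\nu'},y_\nu-y_{\nu'}),\qquad
\Phi(x,y)=\frac{1}{\sqrt{1-2iPx}}\exp\left(\frac{-\pi P^2y^2}{1-2iPx}\right).
\]
We have $\Phi(0,y)=e^{-\pi P^2y^2}$ and $m\leq P$. So by \eqref{row}, for each $\nu$ the
terms with $\nu'$ parallel to $\nu$, including $\nu'=\nu$, contribute $O(1)$ in absolute
value. Let $\cN_g(\rho)$ be the sum of $|\Phi|$ over the non-parallel pairs with
$|x_\nu-x_{\nu'}|\leq\rho$.

\begin{lemma}\label{Lnear}
For $1/P\leq\rho\leq2$ we have
\[
\int_{\GG}\cN_g(\rho)\dd g\ll\mu Q^\varepsilon K^3\rho^{3/2}.
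\]
\end{lemma}

\begin{proof}
Put $x_+=\max\{|x|,1/P\}$ and $r=\max\{x_+,|y|\}$. For $|x|\leq\rho$,
\[
\Phi(x,y)\ll(Px_+)^{-1/2}\exp\left(-\frac{y^2}{2x_+^2}\right)
\ll(Pr)^{-1/2}\min\left\{1,\frac{\rho^2}{r^2}\right\}.
\]
Divide $r$ into dyadic ranges and apply Lemma \ref{Lpair}.
\end{proof}

Together with \eqref{first}, this shows that the pairs with
$|x_\nu-x_{\nu'}|\leq2K^{-2}$ contribute $O(\mu Q^\varepsilon)$ to $\int\cD(g)\dd g$. For
the other pairs we use the expansion
\begin{equation}\label{kernel}
\Phi(x,y)=\frac{\exp(-\pi y^2/4x^2)}{\sqrt{-2iPx}}\,e\left(-\frac{Py^2}{4x}\right)
+O\big(K^7P^{-3/2}\big),
\end{equation}
valid for $K^{-2}\leq|x|\leq1$ and $|y|\leq1$. We distinguish two cases according to the
size of $m$.

\medskip

\noindent{\bf 5.2. The case $m\geq P^{1/4}$.}
Here the rows are long, and we find cancellation within each pair of rows. Take two rows
with $|x-x'|\geq K^{-2}$, and let $\zeta,\zeta'$ be their steps in \eqref{row}. We may
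replace $y_l$ by $y_0+l\zeta$, and likewise in the second row, within the error term of
\eqref{kernel}. The Gaussian factor in \eqref{kernel}, as a function of $y$, is the
Fourier transform of a probability measure, so it separates at no cost. The two rows
therefore contribute
\[
\ll\frac{K}{\sqrt P}\sup_{|a_l|,|b_{l'}|\leq1}
\Big|\sum_{l,l'\ll m}a_lb_{l'}e(\theta ll')\Big|+\frac{K^7m^2}{P^{3/2}},
\]
where, by \eqref{row} and \eqref{move},
\[
\theta=\frac{P\zeta\zeta'}{2(x-x')}=\theta_0J^3,\qquad
\theta_0=\frac1{4\pi q^2t^2c\upsilon^3}.
\]
By Cauchy's inequality this contribution is $O(KP^{-1/2}\Theta(\theta))$, where
\[
\Theta(\theta)^2=m^2\sum_{h\ll m}\min\big\{m,\|h\theta\|^{-1}\big\}.
\]
The term $h=0$ absorbs the error term. By \eqref{csize} and \eqref{mdef} we have
$|\theta_0|\gg P/m^2\geq K^{-6}$. Hence
\[
\int_{J\asymp1}\Theta(\theta_0J^3)^2\dd J\ll K^6m^3\log Q .
\]

We now integrate over $\GG$ and unfold the first row. This leaves an integral over
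$[\xi,\upsilon,\beta]$ with $0\leq\xi<1$, $\upsilon\asymp X/t$ and
$0\leq\beta\leq2\pi P/\Lambda^2$, a region of volume $O(\mu/m)$. The second row is
specified by the bottom row $(c,d)$ of an element of $\Gamma$, with $N\mid c$,
$0<|c|\ll\mu/m$ and $J=c\xi+d\asymp1$. For fixed $c$, the sum over $d\in\mathbb Z$ and the
integral over $\xi$ combine into the integral over $J$. The total contribution is
\[
\ll Q^\varepsilon\,\frac{\mu}{m}\cdot\frac{\mu}{mN}\cdot\frac{K}{\sqrt P}\cdot K^3m^{3/2}
=\mu Q^\varepsilon K^7m^{-1/2}\ll\mu Q^\varepsilon .
\]
This proves Proposition \ref{P2} for $m\geq P^{1/4}$.

\section{Estimating $\cD(g)$--II}

Assume now that $m<P^{1/4}$. Partition the plane into squares of side $P^{-1/4}$, which we
call cells. Let $n_\nu$ be the number of $\nu'\in\cX_g$ such that $(x_{\nu'},y_{\nu'})$ is
in the same cell as $(x_\nu,y_\nu)$. By \eqref{row} a cell contains $O(1)$ members of each
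row. Hence \eqref{first} and Lemma \ref{Lpair} give
\begin{equation}\label{cells}
\int_{\GG}\sum_{\nu\in\cX_g}n_\nu\dd g\ll\mu Q^\varepsilon K^3 .
\end{equation}
Let $\cX_g^\flat$ consist of the $\nu$ with $n_\nu>K^9$, and let $\cX_g^\sharp$ be its
complement. Define $\cD^\flat(g)$ and $\cD^\sharp(g)$ by restricting the sum in $\cD(g)$ to
these sets. Then $\cD\leq2\cD^\flat+2\cD^\sharp$.

\medskip

\noindent{\bf 6.1. Bounding $\cD^\flat(g)$.}
By \eqref{cells} we have $\int\#\cX_g^\flat\dd g\ll\mu Q^\varepsilon K^{-6}$. Split the
range of $x_\nu$ into $O(K^6)$ intervals of length $K^{-6}$, and apply Cauchy's inequality
before opening the square. This gives
\[
\cD^\flat(g)\ll K^6\big(\#\cX_g^\flat+\cN_g(K^{-6})\big).
\]
By Lemma \ref{Lnear}, $\int_{\GG}\cD^\flat(g)\dd g\ll\mu Q^\varepsilon$.

\medskip

\noindent{\bf 6.2. Estimating $\cD^\sharp(g)$.}
We use the following estimate, whose proof is given in \S6.3.

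\begin{lemma}\label{Lbil}
Let $\varrho=P^{-1/100}$ and $P/4\leq|T|\leq P^{11/10}$. Let $(U,V)$ and $(U',V')$ run over
two finite families in $[-\varrho,\varrho]^2$, each having $O(1)$ members in any square of
side $P^{-1/4}$. For any coefficients of modulus at most $1$,
\[
\sum_{(U,V)}\sum_{(U',V')}a_{U,V}\,b_{U',V'}\,
e\left(T\,\frac{V^2U'+2VV'+UV'^2}{1-UU'}\right)\ll\varrho^4P^{1-\kappa}.
\]
\end{lemma}

Cut the range of $x$ into intervals of length $K^{-2}$, and so cut $[0,1]^2$ into strips.
Pairs lying in equal or adjacent strips were dealt with in \S5.1. Call the other pairs
\emph{distant}; they have $|x-x'|\geq K^{-2}$. Split $\cX_g^\sharp$ into at most $K^9$
layers, each with at most one member in any cell. A layer has $O(\sqrt P)$ members. Cut the
strips into $O(\rho^{-2})$ rectangles with sides at most $\rho=\varrho/(100K^2)$.

Fix two layers and two rectangles in distant strips. Choose points $(x_1,y_1)$ and
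$(x_2,y_2)$ in these rectangles, and put $\Delta=x_1-x_2$ and $v=(y_1-y_2)/\Delta$. For
$(x,y)$ in the first rectangle and $(x',y')$ in the second, define
\begin{align*}
U&=\frac{x-x_1}{x-x_2},& V&=(1-U)\big(y-y_1-v(x-x_1)\big),\\
U'&=\frac{x'-x_2}{x'-x_1},& V'&=(1-U')\big(y'-y_2-v(x'-x_2)\big).
\end{align*}
All four numbers lie in $[-\varrho,\varrho]$. The inverse map
\[
x=x_1+\frac{\Delta U}{1-U},\qquad y=y_1+\frac{(y_1-y_2)U+V}{1-U}
\]
has bounded derivatives, and the same holds for the primed variables. So both families
satisfy the spacing condition of Lemma \ref{Lbil}. We have
\[
x-x'=\frac{\Delta(1-UU')}{(1-U)(1-U')},\qquad
y-y'=\frac{V}{1-U}-\frac{V'}{1-U'}+v(x-x'),
\]
and therefore
\begin{align*}
\frac{(y-y')^2}{x-x'}={}&2v(y-y')-v^2(x-x')
+\frac1\Delta\left(\frac{V^2}{1-U}+\frac{V'^2}{1-U'}\right)\\
&-\frac1\Delta\cdot\frac{V^2U'+2VV'+UV'^2}{1-UU'} .
\end{align*}
The terms on the first line separate and can be absorbed into the coefficients.

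On our pair of rectangles, the amplitude in \eqref{kernel} equals a constant of size
$O(KP^{-1/2})$, up to an error $O(K^3\rho P^{-1/2})$. Apply Lemma \ref{Lbil} with
$T=P/(4\Delta)$ and sum over the $O(\rho^{-4})$ pairs of rectangles. The distant pairs from
two layers contribute
\[
\ll\rho^{-4}\frac{K}{\sqrt P}\,\varrho^4P^{1-\kappa}
+P\left(\frac{K^3\rho}{\sqrt P}+\frac{K^7}{P^{3/2}}\right)\ll K^9P^{1/2-\kappa}.
\]
Summing over the layers and integrating over $\GG$, we get
\[
\int_{\GG}\cD^\sharp(g)\dd g\ll\mu Q^\varepsilon+N^{1+\varepsilon}K^{27}P^{1/2-\kappa}
\ll\mu Q^\varepsilon,
\]
since $K\leq P^{\kappa/30}$. This completes the proof of Proposition \ref{P2}.

\medskip

\noindent{\bf 6.3. Proof of Lemma \ref{Lbil}.}
Put $n=\varrho P^{1/4}=P^{6/25}$. The points $v=(U,V)/\varrho$ and $v'=(U',V')/\varrho$ form
$n$-spaced families $\cY$ and $\cY'$. Let
\[
\cJ=\{(j,1),\,(j,2),\,(j+1,0):0\leq j\leq110\}.
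\]
In the notation of \S2.2 we have $d=112$, $\#\cJ=333$ and $s_0=18649$. Let
$\bj\mapsto\bj^*$ be the involution of $\cJ$ which fixes $(j,1)$ and exchanges $(j,2)$ with
$(j+1,0)$. Put
\[
T_{\bj}=|T|\varrho^{2j_1+j_2+1},\qquad\text{so that}\quad T_{\bj^*}=T_{\bj}.
\]
Expanding $(1-UU')^{-1}$ as a geometric series, the phase becomes
\[
\pm\sum_{\bj\in\cJ}c_{\bj}T_{\bj}\,v^{\bj}\,v'^{\,\bj^*}+O(P^{-1}),\qquad
c_{\bj}\in\{1,2\}.
\]
Dropping the error term costs $O(n^4/P)$. Let $\mathcal B$ be the resulting bilinear form,
and let $s=113s_0$. H\"older's inequality, applied first in $v$ and then in the $s$ copies
of $v'$, gives
\[
|\mathcal B|^{s^2}\ll n^{4s(s-1)}\Bigg|\sum_{\mathbf v\in\cY^s}\sum_{\mathbf v'\in\cY'^s}
a_{\mathbf v}b_{\mathbf v'}\,e\Bigg(\pm\sum_{\bj\in\cJ}c_{\bj}T_{\bj}
\sum_{l\leq s}v_l^{\bj}\sum_{l'\leq s}v_{l'}'^{\,\bj^*}\Bigg)\Bigg|
\]
with new coefficients of modulus at most $1$. The numbers $\epsilon_{\bj}=1/T_{\bj}$
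increase in each coordinate of $\bj$. By Lemmas \ref{Ldls} and \ref{Lvin},
\[
\left(\frac{|\mathcal B|}{n^4}\right)^{2s^2}\ll\prod_{\bj\in\cJ}(1+T_{\bj})
\min\Big\{1,\max\big\{T_{\bj}^{-1},n^{-|\bj|/2}\big\}\Big\}^2 .
\]
There are $26$ indices with $|\bj|\leq9$, and each contributes $O(P^{11/10})$. For
$|\bj|\geq10$ we have $n^{|\bj|/2}\geq P^{6/5}\geq T_{\bj}$, so the factor is
$O(\min\{1,T_{\bj}^{-1}\})$. Among these are the $60$ indices with $10\leq j_1\leq29$, for
which $2j_1+j_2+1$ has mean $41$. The product is therefore
\[
\ll P^{26\cdot11/10-60(1-41/100)}\leq P^{-6}.
\]
Thus $\mathcal B\ll n^4P^{-3/s^2}$. Since $n^4=\varrho^4P$ and $3/s^2>6\cdot10^{-13}$, the
lemma follows. \qed

\begin{thebibliography}{99}

\bibitem{Agg} K. Aggarwal, \emph{Weyl bound for $GL(2)$ in $t$-aspect via a simple delta
method}, J. Number Theory 208 (2020).

\bibitem{BH} V. Blomer and G. Harcos, \emph{Hybrid bounds for twisted $L$-functions},
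J. Reine Angew. Math. 621 (2008).

\bibitem{BM} V. Blomer and D. Mili\'cevi\'c, \emph{$p$-adic analytic twists and strong
subconvexity}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(1/2+it)$},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. 13 (1986).

\bibitem{BMN} A. Booker, M. Milinovich and N. Ng, \emph{Subconvexity for modular form
$L$-functions in the $t$ aspect}, Adv. Math. 341 (2019).

\bibitem{Byk} V. A. Bykovskii, \emph{A trace formula for the scalar product of Hecke series
and its applications}, J. Math. Sci. 89 (1998).

\bibitem{CI} J. B. Conrey and H. Iwaniec, \emph{The cubic moment of central values of
automorphic $L$-functions}, Ann. of Math. 151 (2000).

\bibitem{GLQ} Z. Gao, S. Luo and Z. Qi, \emph{Hybrid Weyl-type bound for $p$-power twisted
$GL(2)$ $L$-functions}, arXiv:2303.03744.

\bibitem{Good} A. Good, \emph{The square mean of Dirichlet series associated with cusp
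forms}, Mathematika 29 (1982).

\bibitem{HMQ} R. Holowinsky, R. Munshi and Z. Qi, \emph{Beyond the Weyl barrier for $GL(2)$
exponential sums}, Adv. Math. 426 (2023).

\bibitem{HMSS} R. Holowinsky, R. Munshi, P. Sharma and J. Streipel, \emph{Sub-Weyl bound for
$GL(2)$ via trivial delta}, preprint, 2025.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc.
Colloq. Publ. 53, 2004.

\bibitem{Jut} M. Jutila, \emph{Lectures on a Method in the Theory of Exponential Sums},
Tata Institute of Fundamental Research, 1987.

\bibitem{Khan} R. Khan, \emph{On subconvexity bounds for twisted $L$-functions},
arXiv:2006.05984.

\bibitem{MS} R. Munshi and S. K. Singh, \emph{Weyl bound for $p$-power twist of $GL(2)$
$L$-functions}, Algebra Number Theory 13 (2019).

\bibitem{PY} I. Petrow and M. P. Young, \emph{The Weyl bound for Dirichlet $L$-functions of
cube-free conductor}, Ann. of Math. 192 (2020).

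\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{Ven} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and
subconvexity}, Ann. of Math. 172 (2010).

\bibitem{Yang} L. Yang, \emph{Relative trace formula and twisted $L$-functions: the Burgess
bound}, preprint.

\end{thebibliography}

\end{document}
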